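\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Le}{Lemma}[section]
\newtheorem{Def}[Le]{Definition}
\newtheorem{St}[Le]{Proposition}
\newtheorem{Cor}[Le]{Corollary}
\newtheorem{Rem}[Le]{Remark}
\newtheorem{Ex}[Le]{Example}
\newtheorem{Th}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Me}{\mathbf{M}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\scalprod}[2]{\langle{#1},{#2}\rangle}
\DeclareMathOperator{\BV}{BV}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Isomorphic classification of Sobolev and $\BV$ spaces for $p=1$}
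\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Sobolev spaces $W_1^m(\R^d)$, $m\geq1$, $d\geq2$, are pairwise non-isomorphic as Banach spaces, and so are the spaces $\BV^m(\R^d)$. Moreover, $W_1^m(\R^d)$ is isomorphic to a complemented subspace of $W_1^{m'}(\R^{d'})$ if and only if $m=m'$ and $d\leq d'$. This follows from a rigidity theorem for the spaces $W_1^\Omega$ of summable vector fields whose Fourier transforms take values in an even bundle $\Omega$. Under two non-degeneracy assumptions, two such spaces are isomorphic if and only if their bundles coincide up to linear changes of the dependent and independent variables.
\end{abstract}

\section{Sobolev and $\BV$ spaces as Banach spaces}\label{S1}

All Banach spaces in this paper are real. For a non-empty open set $U\subset\R^d$, the symbol $\Me(U,\R^\ell)$ stands for the space of $\R^\ell$-valued charges of finite variation; measures are non-negative. The space $W_1^m(U)$ consists of the functions whose derivatives of order at most $m$ are summable. In $\BV^m(U)$, the derivatives of order $m$ may be charges. In both cases the norm is $\sum_{i\leq m}\|\nabla^iu\|$.

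A \emph{bundle} is a smooth mapping $\Omega$ from $\R^d\setminus\{0\}$ to a Grassmannian of non-zero subspaces of $\R^\ell$ such that $\Omega(t\xi)=\Omega(\xi)$ for all real $t\ne0$. The subspaces $\Omega(\xi)$ are its fibers, and $\dim\Omega$ is their dimension. Following \cite{Stolyarov2022}, we put
\begin{equation}
\BV^\Omega=\big\{f\in\Me(\R^d,\R^\ell)\ \big|\ \hat f(\xi)\in\Omega(\xi)+i\Omega(\xi)\ \text{for all }\xi\ne0\big\},\qquad W_1^\Omega=\BV^\Omega\cap L_1.
\end{equation}
The symbol of a homogeneous elliptic operator with real coefficients produces a bundle by taking images. The parameters of a second bundle $\Omega'$ will be called $d'$ and $\ell'$.

\begin{Def}
A bundle is \emph{indecomposable} if there is no splitting $\R^\ell=E_1\oplus E_2$ into non-zero subspaces such that $\Omega(\xi)=(\Omega(\xi)\cap E_1)\oplus(\Omega(\xi)\cap E_2)$ for all $\xi$. It is \emph{separating} if $\Omega(\xi)=\Omega(\eta)$ only for parallel $\xi$ and $\eta$.
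\end{Def}

\begin{Rem}
The fibers of an indecomposable bundle span $\R^\ell$. If $\ell\geq2$, their intersection is trivial, because a common line would split off. Thus, indecomposability strengthens the cancellation condition of \cite{VanSchaftingen2013} and \cite{Stolyarov2022}.
\end{Rem}

\begin{Ex}\label{Examples}
Let $d\geq2$. The bundle $\Omega(\xi)=\R\,\xi^{\otimes m}$ in the space of symmetric tensors describes gradients of order $m$. The bundle $\Omega(\xi)=\xi\wedge\Lambda^{q-1}(\R^d)$, $1\leq q\leq d-1$, describes closed $q$-forms; the case $q=d-1$ is that of solenoidal fields. The bundle $\Omega(\xi)=\xi\odot\R^d$ describes symmetric gradients. All these bundles are separating. They are also indecomposable. Indeed, a line that is an intersection of fibers must lie in $E_1$ or in $E_2$, and in each case there is a connected family of such lines that spans the whole space. These are the lines generated by $\xi^{\otimes m}$, by $\xi_1\wedge\ldots\wedge\xi_q$, and by $\xi\odot\eta$ with non-parallel $\xi$ and $\eta$, respectively.
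\end{Ex}

\begin{Th}\label{Classical}
Let $m,m',d'\geq1$ and $d\geq2$, let $U\subset\R^d$ and $U'\subset\R^{d'}$ be non-empty open sets. Let $X$ be $W_1^m(U)$ or $\BV^m(U)$, and let $Y$ be $W_1^{m'}(U')$ or $\BV^{m'}(U')$. If $X$ is isomorphic to a complemented subspace of $Y$, then $m=m'$ and $d\leq d'$.
\end{Th}

The conditions are sharp. If $d\leq d'$, then $W_1^m(\R^d)$ embeds into $W_1^m(\R^{d'})$ by tensoring with a bump function, and integration in the extra variables is a left inverse. The same applies to $\BV^m$. In dimension one, $W_1^m(\R)$ is isomorphic to $L_1$ for every $m$.

\begin{Cor}
The spaces $W_1^m(\R^d)$, $m\geq1$, $d\geq2$, are pairwise non-isomorphic. So are the spaces $\BV^m(\R^d)$. The same holds with cubes in place of $\R^d$.
\end{Cor}

For general bundles, the Banach space structure determines the whole constraint.

\begin{Th}\label{Classification}
Let $\Omega$ and $\Omega'$ be indecomposable separating bundles, $d,d'\geq2$. The following statements are equivalent.
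\begin{enumerate}[1\textup)]
\item The spaces $W_1^\Omega$ and $W_1^{\Omega'}$ are isomorphic.
\item The spaces $\BV^\Omega$ and $\BV^{\Omega'}$ are isomorphic.
\item There are invertible linear maps $A\colon\R^\ell\to\R^{\ell'}$ and $L\colon\R^d\to\R^{d'}$ such that $A\Omega(\xi)=\Omega'(L\xi)$ for all $\xi\ne0$.
\end{enumerate}
\end{Th}

For closed $q$-forms, $\dim\Omega/\ell=q/d$, which gives the next corollary.

\begin{Cor}
The spaces of summable closed $q$-forms on $\R^d$, $1\leq q\leq d-1$, are pairwise non-isomorphic. In particular, summable gradients and summable solenoidal fields on $\R^d$ form isomorphic spaces only when $d=2$.
\end{Cor}

The question how a space of smooth functions depends on the number of variables goes back to Banach; see the discussion in \cite{ANN2018}. For $1<p<\infty$ there is no dependence, since Bessel potentials identify $W_p^m(\R^d)$ with $L_p$. Kislyakov \cite{Kislyakov1975} used the Sobolev embedding at $p=1$ to separate spaces of smooth functions in several variables from the classical Banach spaces. Pe{\l}czy\'nski and Wojciechowski \cite{PW2002} showed that $W_1^m$ and $\BV^m$ in several variables are not isomorphic to Banach lattices. See \cite{KMS2015} for other results of this kind and \cite{PW2003} for a survey. The embedding theorem was extended to all canceling bundles in \cite{Stolyarov2022}, where the link to isomorphic types is also pointed out. The obstructions used in these papers are common to all $m$ and all $d\geq2$. To the best of our knowledge, it has not been known whether $W_1^1(\R^2)$ is isomorphic to $W_1^1(\R^3)$, or whether $\BV(\R^2)$ is isomorphic to $\BV(\R^3)$.

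The evenness of our bundles matters. The real Hardy class on $\R^d$ is described by a complex bundle that is not even, and its isomorphic type does not depend on $d$ by Maurey's theorem \cite{Maurey1980}.

We treat all the spaces above at once. Only their local high frequency structure will be used.

\begin{Def}\label{Modeled}
A Banach space $X$ is \emph{modeled on} $\Omega$ if there are a non-empty open set $U\subset\R^d$ and a bounded operator $D\colon X\to\Me(U,\R^\ell)$ with two properties.
\begin{enumerate}[1\textup)]
\item If $x_n\to0$ weakly in $X$, then $\|x_n\|-\|Dx_n\|\to0$.
\item For every $\chi\in C_0^\infty(U)$ there are bounded operators $M_\chi\colon X\to X$, $R_\chi\colon X\to\BV^\Omega$, and $E_\chi\colon W_1^\Omega\to X$ such that $DM_\chi-\chi D$, $R_\chi-\chi D$, and $DE_\chi-\chi$ are compact.
\end{enumerate}
\end{Def}

\begin{St}\label{ModelExamples}
The spaces $W_1^\Omega$ and $\BV^\Omega$ are modeled on $\Omega$. The spaces $W_1^m(U)$ and $\BV^m(U)$ are modeled on the bundle $\R\,\xi^{\otimes m}$.
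\end{St}
\begin{proof}
Fix an even real Schwartz function $\psi$ with $\hat\psi=1$ near the origin. Let $\Pi$ be the Fourier multiplier with the symbol $(1-\hat\psi(\xi))\pi_{\Omega(\xi)}$, where $\pi_V$ is the orthogonal projection onto $V$. Away from the origin, its kernel $K$ satisfies $|K(x)|\lesssim|x|^{-d}(1+|x|)^{-1}$. The commutator of $\Pi$ and $\chi$ has the kernel $K(x-y)(\chi(y)-\chi(x))$. As an $L_1(dx)$-valued function of $y$, this kernel is continuous and vanishes at infinity. So the commutator is compact from $\Me$ to $L_1$, and so is the map $f\mapsto\chi\,(\psi*f)$. Since $\Pi f=f-\psi*f$ on $\BV^\Omega$,
\begin{equation}\label{Commutator}
f\mapsto\Pi[\chi f]-\chi f\quad\text{is compact from $\BV^\Omega$ to $L_1$}.
\end{equation}
Thus, for $W_1^\Omega$ and $\BV^\Omega$ we let $D$ be the inclusion and define all three operators as $f\mapsto\Pi[\chi f]$.

For the classical spaces, put $D=\nabla^m$, $M_\chi u=\chi u$, and $R_\chi u=\nabla^m(\chi u)$. Any $f\in W_1^\Omega$ equals $\nabla^mu$ for a unique $u$ whose derivatives of order less than $m$ have mean zero on a fixed ball containing the support of $\chi$. Put $E_\chi f=\chi u$. The required compactness follows from the Poincar\'e inequality and Rellich's theorem. The lower order derivatives of a weakly null sequence tend to zero in $L_1$ locally by Rellich's theorem. They are tight by the Dunford--Pettis theorem, so they tend to zero in $L_1(U)$. This gives the first property.
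\end{proof}

Here is the main result.

\begin{Th}\label{Main}
Let $X$ be modeled on an indecomposable bundle $\Omega$, and let $Y$ be modeled on a bundle $\Omega'$. Assume $X$ is isomorphic to a complemented subspace of $Y$.
\begin{enumerate}[1\textup)]
\item There is an injective linear map $A\colon\R^\ell\to\R^{\ell'}$ that sends every fiber of $\Omega$ into a fiber of $\Omega'$.
\item Assume also that $d\geq2$, both bundles are separating, and $\dim\Omega=\dim\Omega'$. Then there are injective linear maps $A$ and $L\colon\R^d\to\R^{d'}$ such that $A\Omega(\xi)=\Omega'(L\xi)$ for all $\xi\ne0$.
\end{enumerate}
\end{Th}

\begin{proof}[Derivation of Theorems \ref{Classical} and \ref{Classification}]
In Theorem \ref{Classification}, the third statement implies the other two by means of the map $f\mapsto Af(L^*\,\cdot)$. If the spaces are isomorphic, we apply Theorem \ref{Main} in both directions. Its first part gives $\ell=\ell'$ and $\dim\Omega=\dim\Omega'$. Its second part then gives $d=d'$ and the third statement.

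In Theorem \ref{Classical}, we obtain $d\leq d'$ and $A\xi^{\otimes m}=c(\xi)(L\xi)^{\otimes m'}$ with a scalar function $c$. Two coordinates of $L\xi$ are linearly independent forms, so $c$ is a homogeneous polynomial of degree $m-m'$. Since $A$ is injective, the coordinates of $A\xi^{\otimes m}$ span all homogeneous polynomials of degree $m$. They are all divisible by $c$. Hence $c$ is constant and $m=m'$.
\end{proof}

The first part of Theorem \ref{Main} also shows that Korn's inequality has no isomorphic substitute at $p=1$. For $d\geq2$, the space of summable symmetric gradients is not isomorphic to a complemented subspace of any $\BV^m(U')$, because the fibers have dimensions $d$ and $1$. We do not know the classification of the spaces generated by non-separating bundles.

The idea of the proof is that an arbitrary operator on $W_1^\Omega$ acts on generic high frequencies as a sum of weighted compositions $f\mapsto A(y)f(\sigma(y))$. Ornstein's non-inequality \cite{Ornstein1962} forces the matrix $A(y)$ to be the same for all directions of the frequency.

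Section \ref{S2} transfers the problem to martingales. Martingale models of constrained spaces come from \cite{Janson1977} and \cite{ASW2021}, and transference along fast growing frequencies is the method of \cite{Bourgain1983}. Section \ref{S3} contains two known lemmas on dyadic martingales. Section \ref{S4} constructs the weighted compositions. It is patterned after the atomic part of an operator on $L_1$ in Kalton's representation \cite{Kalton1978}, although our operators need not extend to $L_1$. In Section \ref{S5}, the left inverse is used to show that one of the matrices is injective. Section \ref{S6} finds $L$ by a blow-up argument and concludes the proof.

\section{Transference to martingales}\label{S2}

Let $h$ be the $1$-periodic function equal to $1$ on $[0,\frac12)$ and to $-1$ on $[\frac12,1)$. Enumerate all pairs $(\lambda_j,c_j)\in(\Z^d\setminus\{0\})\times\mathbb{Q}$, $j\in\N$, and put
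\begin{equation}
h_j(t)=h(\scalprod{\lambda_j}{t}+c_j),\quad t\in\Tor^d;\qquad V_j=\Omega(\lambda_j).
\end{equation}
The subspaces $V_j$ are dense among the fibers and span $\R^\ell$.

The functions $h_1,\ldots,h_k$ split $\Tor^d$ into finitely many joint level sets. Those of positive measure form a finite probability space $G_k$, and $h_j$ is a function on $G_k$ when $j\leq k$. Let $G=\prod_kG_k$ with the product measure $P$. A \emph{cell} of generation $k$ is obtained by fixing the first $k$ coordinates. We denote the set of such cells by $\DD_k$, and the one containing $x$ by $Q_k(x)$.

Put $r_{k,j}(x)=h_j(x_k)$ for $j\leq k$. An \emph{elementary function of step} $k$ is a function
\begin{equation}
\one_Q\,r_{k,j}\,v,\qquad Q\in\DD_{k-1},\quad j\leq k,\quad v\in V_j.
\end{equation}
Let $\MM$ be the linear span of all elementary functions, with the norm of $L_1(G,\R^\ell)$. If $f\in\MM$, its part $\Delta_kf$ of step $k$ is its $k$-th martingale difference, so $\|\Delta_kf\|\leq2\|f\|$.

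\begin{St}\label{Transference}
If $X$ is modeled on $\Omega$, there are bounded operators $T\colon\MM\to X$ and $S\colon X\to\Me(G,\R^\ell)$ such that
\begin{gather}
\|STf-f\|\leq\tfrac12\|f\|,\qquad f\in\MM;\label{LeftInverse}\\
\lim_{k\to\infty}\ \sup_{\|x\|\leq1}\ \sum_{Q\in\DD_{k-1}}\dist\Big(\int_Qr_{k,j}\,dSx,\ V_j\Big)=0,\qquad j\in\N.\label{Constraint}
\end{gather}
\end{St}
\begin{proof}
Let $\delta=\frac1{10}$. Fix $\varphi,\chi\in C_0^\infty(U)$ such that $\varphi\geq0$, $\int\varphi=1$, and $\chi=1$ on the support of $\varphi$. We will choose Fej\'er kernels $\Phi_k$ on $\Tor^d$ and numbers $t_k$ inductively. For $a\in G_k$, let $\rho_a=\Phi_k*\one_a$. These are non-negative trigonometric polynomials with sum one. For a cell $Q=(a_1,\ldots,a_k)$, put
\begin{equation}
\rho_Q(x)=\prod_{i\leq k}\rho_{a_i}(t_ix),\quad x\in\R^d;\qquad T_0[\one_Qv]=\varphi\rho_Qv;\qquad S_0[g](Q)=\int\rho_Q\,dg.
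\end{equation}
These definitions are consistent under subdivision of cells. The operator $S_0$ is a contraction from $\Me(\R^d,\R^\ell)$ to $\Me(G,\R^\ell)$. We impose three requirements at step $k$.

First, we ask that
\begin{equation}\label{NearIdentity}
\int\varphi\rho_Q<(1+\delta)P(Q),\qquad\int\varphi\rho_Q^2>(1-\delta)P(Q),\qquad Q\in\DD_k.
\end{equation}
As $t_k\to\infty$, these integrals tend to the corresponding integrals for the parent of $Q$, multiplied by $\int\rho_{a_k}=|a_k|$ and by $\int\rho_{a_k}^2$. The last number is as close to $|a_k|$ as we wish if $\Phi_k$ has large order. So we fix such a $\Phi_k$, and then \eqref{NearIdentity} holds for all large $t_k$.

Second, consider an elementary function $f=\one_Qr_{k,j}v$. We have
\begin{equation}
T_0f(x)=\varphi(x)\rho_Q(x)\,(\Phi_k*h_j)(t_kx)\,v.
\end{equation}
The spectrum of $\Phi_k*h_j$ lies in $\Z\lambda_j\setminus\{0\}$. Thus, $T_0f$ is a combination, with fixed coefficients, of functions $\varphi(x)e^{2\pi i\scalprod{\xi}{x}}v$. As $t_k\to\infty$, these frequencies $\xi$ tend to infinity and their directions tend to $\pm\lambda_j/|\lambda_j|$. Consequently, $\|\Pi T_0f-T_0f\|_{L_1}\to0$, and $\Pi T_0f\to0$ weakly in $W_1^\Omega$. The operator $R_\chi E_\chi-\chi^2$ is compact, so $\|R_\chi E_\chi\Pi T_0f-T_0f\|\to0$ as well. We ask that $\Pi T_0-T_0$ and $R_\chi E_\chi\Pi T_0-T_0$ have norms at most $\delta2^{-k}$ on the finite dimensional span of the elementary functions of step $k$.

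Third, let $g\in\BV^\Omega$. The vector $\int_Qr_{k,j}\,dS_0g$ is a combination, with fixed coefficients, of the values of $\hat g$ at frequencies of the same kind. Its distance to $V_j$ is therefore $o(1)\|g\|$ as $t_k\to\infty$. We ask that the sum of these distances over $Q\in\DD_{k-1}$ be at most $2^{-k}\|g\|$ for all $j\leq k$.

Put $T=E_\chi\Pi T_0$ and $S=S_0R_\chi$. The third requirement gives \eqref{Constraint}. By \eqref{NearIdentity}, $\|T_0\|\leq1+\delta$. Moreover, the non-negative matrix $(\int\varphi\rho_Q\rho_{Q'})_{Q,Q'\in\DD_k}$ has row sums at most $(1+\delta)P(Q)$ and diagonal entries at least $(1-\delta)P(Q)$, for every $k$. Hence $\|S_0T_0f-f\|\leq3\delta\|f\|$. By the second requirement, $T$ is bounded and $\|R_\chi T-T_0\|\leq2\delta$. This proves \eqref{LeftInverse}.
\end{proof}

\begin{Rem}\label{Thinning}
Let $k_1<k_2<\ldots$. Sending $x_{k_n}\in G_{k_n}$ to the element of $G_n$ that contains it up to a null set defines a measure preserving map $G\to G$. Composition with this map is an isometry of $\MM$ into itself, and the push-forward of charges is its left inverse. If we compose $T$ with the former and $S$ with the latter, then \eqref{LeftInverse} and \eqref{Constraint} remain true. We call this operation \emph{thinning}.
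\end{Rem}

\section{Patterns and Ornstein's non-inequality}\label{S3}

A \emph{pattern} is a function $F$ on $\{-1,1\}^N$, together with indices $j_1,\ldots,j_N$, such that
\begin{equation}
F(\eps)=\sum_{p=1}^NF_p(\eps_1,\ldots,\eps_{p-1})\,\eps_p,\qquad F_p\ \text{takes values in }V_{j_p}.
\end{equation}
Norms of functions on $\{-1,1\}^N$ are $L_1$ norms with respect to the uniform probability. Given linear maps $B_p$ defined on $V_{j_p}$, we write $[B_p]F=\sum_p(B_pF_p)\eps_p$.

Let $s=(s_Q)$ be independent symmetric signs indexed by all cells. For sufficiently large steps $\kk=(k_1<\ldots<k_N)$, put
\begin{equation}
\tilde r_p=\sum_{Q\in\DD_{k_p-1}}s_Q\one_Qr_{k_p,j_p},\qquad F_{\kk,s}=F(\tilde r_1,\ldots,\tilde r_N)\in\MM.
\end{equation}
For fixed $s$, the vector $(\tilde r_p)_p$ is uniformly distributed and independent of the first $k_1-1$ coordinates. For fixed $x\in G$, the vector $(\tilde r_p(x))_p$ is uniformly distributed with respect to $s$. In particular, for a fixed cell $Q$ and large $k_1$,
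\begin{equation}\label{PatternNorm}
\|\one_QF_{\kk,s}\|=P(Q)\|F\|,\qquad\text{and}\quad\one_QF_{\kk,s}\to0\ \text{weakly as }k_1\to\infty,
\end{equation}
whatever the other steps and the signs are.

The first lemma is the usual necessary condition for a Haar multiplier to act on $L_1$; compare \cite{SemenovUksusov2012}.

\begin{Le}\label{Dirac}
For any vectors $u_1,\ldots,u_N$,
\begin{equation}
\sum_{p<N}|u_p-u_{p+1}|\leq3\Big\|\sum_{p\leq N}u_p\eps_p\prod_{i<p}(1+\eps_i)\Big\|.
\end{equation}
\end{Le}
\begin{proof}
The event that $\eps_p$ is the first negative sign has probability $2^{-p}$. On this event the sum equals $w_p=\sum_{i<p}2^{i-1}u_i-2^{p-1}u_p$. It remains to observe that $w_{p+1}-w_p=2^p(u_p-u_{p+1})$.
\end{proof}

The second lemma is a martingale form of Ornstein's theorem. The proof is the argument of Kirchheim and Kristensen \cite{KK2016}.

\begin{Le}\label{Ornstein}
For any $q\in\N$ and $\delta>0$ there is a function
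\begin{equation}\label{Laminate}
g=(g_1,\ldots,g_q)=\sum_{p=1}^Nb_p(\eps_1,\ldots,\eps_{p-1})\,\eps_p\,e_{j_p},
\end{equation}
with scalar $b_p$ and the standard basis vectors $e_j$ of $\R^q$, such that $\|g_1\|=1$ and $\|g_j-g_1\|\leq\delta$ for all $j$.
\end{Le}
\begin{proof}
We claim that every Lipschitz, positively one-homogeneous, separately convex function $B$ on $\R^q$ has a linear minorant. The function $t\mapsto B(z+te_q)-tB(e_q)$ is convex and bounded for $t\geq0$, so it does not increase. Its limit $B'(z)\leq B(z)$ at $+\infty$ has the same three properties as $B$, and $B'(z+te_q)=B'(z)+tB(e_q)$. The claim follows by induction on $q$, applied to the restriction of $B'$ to $\R^{q-1}$.

Let $\Psi(z)=\delta^{-1}\sum_j|z_j-z_1|-|z_1|$. Consider the functions \eqref{Laminate} with $j_p\equiv p\pmod q$. It suffices to find one with $\E\Psi(g)<0$. If there is none, then $B(z)=\inf_g\E\Psi(z+g)$ is finite, Lipschitz, and positively one-homogeneous. It is also separately convex, since we may start with $q$ steps of which only one is non-zero and then continue arbitrarily on each branch. Thus, $\Psi\geq B$ has a linear minorant. This is impossible, because $\Psi=-1$ at both points $\pm(1,\ldots,1)$.
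\end{proof}

If $v_j\in V_j$, $j\leq q$, then $F=\sum_jg_jv_j$ is a pattern. For any linear maps $B_j$ from $V_j$ to a common Euclidean space,
\begin{equation}\label{OrnsteinUse}
\bigg|\,\big\|[B_{j_p}]F\big\|-\Big|\sum_jB_jv_j\Big|\,\bigg|\leq\delta\sum_j|B_jv_j|.
\end{equation}
In particular, $\|F\|\to|\sum_jv_j|$ as $\delta\to0$.

\section{Atomic part of an operator}\label{S4}

In this section, $\mu$ is a finite Borel measure on an open set $U'\subset\R^{d'}$, and $\TT\colon\MM\to L_1(\mu,\R^{\ell'})$ is an arbitrary bounded operator. Let $Q$ be a set determined by the first $k-1$ coordinates. We denote by $\TT_{Q,k,j}(y)$ the linear map $v\mapsto\TT[\one_Qr_{k,j}v](y)$ defined on $V_j$.

\begin{Le}\label{Domination}
For every cell $Q$ of generation $n$ and every $j$,
\begin{equation}\label{SupBound}
\int\sup_{k>\max(n,j)}|\TT_{Q,k,j}|\,d\mu\leq2\ell\,\|\TT\|\,P(Q).
\end{equation}
After a thinning, there is a Borel family of measures $\omega_y$ on $G$ such that $\int\omega_y(G)\,d\mu(y)<\infty$ and, for every $j$,
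\begin{equation}\label{Excess}
\lim_{k\to\infty}\int\sum_{Q\in\DD_{k-1}}\big(|\TT_{Q,k,j}(y)|-2^j\omega_y(Q)\big)_+\,d\mu(y)=0.
\end{equation}
\end{Le}
\begin{proof}
Let $v\in V_j$, and let $I$ be a finite set of steps larger than $\max(n,j)$. For any signs $\eps$, the Riesz product
\begin{equation}
f_\eps=\one_Q\Big(\prod_{k\in I}(1+\eps_kr_{k,j})-1\Big)v
\end{equation}
belongs to $\MM$ and has norm at most $2P(Q)|v|$. Since $\one_Qr_{k,j}v=\E_\eps[\eps_kf_\eps]$, we have $|\TT[\one_Qr_{k,j}v]|\leq\E_\eps|\TT f_\eps|$ for all $k\in I$. We integrate and sum over an orthonormal basis of $V_j$ to obtain \eqref{SupBound}.

The function $H^j_Q=\limsup_k|\TT_{Q,k,j}|$ is subadditive with respect to $Q$. Therefore,
\begin{equation}
\omega_y^j(Q)=\lim_{N\to\infty}\sum_{Q'\in\DD_N,\ Q'\subset Q}H^j_{Q'}(y)
\end{equation}
is an increasing limit, and $\int\omega_y^j(G)\,d\mu\leq2\ell\|\TT\|$. For almost every $y$, this is a finite additive function of cells. It extends to a Borel measure, because $G$ is compact and the cells are open and closed. Put $\omega_y=\sum_j2^{-j}\omega_y^j$.

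If $Q$ is a fixed finite union of cells, then $\int(|\TT_{Q,k,j}|-2^j\omega_y(Q))_+\,d\mu\to0$ as $k\to\infty$ by dominated convergence. Choose $k_n$ inductively so that this integral with $k=k_n$ is at most $(n|\DD_{n-1}|)^{-1}$, for all $j\leq n$ and all sets $Q$ determined by the coordinates $k_1,\ldots,k_{n-1}$. Thin along this sequence and replace $\omega_y$ with its push-forward.
\end{proof}

We fix this thinning; note that \eqref{SupBound} holds for the thinned operator as well. Consider the set of atoms and its exhaustion,
\begin{equation}
Z=\big\{(y,x)\ \big|\ \omega_y(\{x\})>0\big\},\qquad Z_n=\big\{(y,x)\ \big|\ \omega_y(\{x\})>\tfrac12\omega_y(Q_n(x))\big\}.
\end{equation}
These are Borel sets, since $\omega_y(\{x\})=\lim_n\omega_y(Q_n(x))$. The sets $Z_n$ increase to $Z$. For a given $y$, a cell of generation $n$ contains at most one $x$ with $(y,x)\in Z_n$. Define a measure $\tilde\mu$ on $Z$ by
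\begin{equation}
\int_Zf\,d\tilde\mu=\int\sum_{x\colon(y,x)\in Z}f(y,x)\,d\mu(y).
\end{equation}
It is finite on each $Z_n$. We also put
\begin{equation}
A_{k,j}(y,x)=r_{k,j}(x)\,\TT_{Q_{k-1}(x),k,j}(y),\qquad\gamma_n=\int_{Z\setminus Z_n}\omega_y(\{x\})\,d\tilde\mu.
\end{equation}
Then $A_{k,j}$ is summable on $Z_n$ for $k>n$, and $\gamma_n\to0$.

\begin{Le}\label{Locality}
Let $F$ be a pattern. Denote by $F^A_{\kk,s}(y,x)$ the value of the function $[A_{k_p,j_p}(y,x)]F$ at the point $(\tilde r_p(x))_p$. Then, for every $n$,
\begin{equation}
\limsup_{k_1\to\infty}\sum_{Q\in\DD_n}\E_s\int\Big|\TT[\one_QF_{\kk,s}](y)-\sum_{x\in Q,\ (y,x)\in Z_n}F^A_{\kk,s}(y,x)\Big|\,d\mu(y)\leq C_F\gamma_n,
\end{equation}
where $C_F$ depends on the pattern only.
\end{Le}
\begin{proof}
We treat the steps one at a time. Let $k=k_p$ and $j=j_p$. The contribution of this step to $\TT[\one_QF_{\kk,s}](y)$ is
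\begin{equation}
\sum_{Q'\in\DD_{k-1},\ Q'\subset Q}s_{Q'}\,\TT_{Q',k,j}(y)\,v_{Q'},
\end{equation}
where $v_{Q'}$ is the value of $F_p(\tilde r_1,\ldots,\tilde r_{p-1})$ on $Q'$. These vectors are bounded and depend only on the signs of earlier generations. If $Q'$ contains a point $x$ with $(y,x)\in Z_n$, its summand is exactly the $p$-th summand of $F^A_{\kk,s}(y,x)$.

Let $\omega_y'$ be the restriction of $\omega_y$ to $\{x\mid(y,x)\notin Z_n\}$. On the remaining cells, $\omega_y(Q')=\omega_y'(Q')$. By orthogonality of the signs, the expected modulus of the sum over these cells does not exceed a constant multiple of
\begin{equation}
2^j\Big(\sum_{Q'\subset Q}\omega_y'(Q')^2\Big)^{1/2}+\sum_{Q'\subset Q}\big(|\TT_{Q',k,j}(y)|-2^j\omega_y(Q')\big)_+.
\end{equation}
The integral of the second term tends to zero by \eqref{Excess}. As $k\to\infty$, the square root decreases to $(\sum_{x\in Q}\omega_y'(\{x\})^2)^{1/2}\leq\sum_{x\in Q}\omega'_y(\{x\})$. We sum over $Q$ and integrate in $y$.
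\end{proof}

Recall that $(\tilde r_p(x))_p$ is uniformly distributed with respect to $s$. This gives
\begin{equation}\label{Uniform}
\E_s|F^A_{\kk,s}(z)|=\big\|[A_{k_p,j_p}(z)]F\big\|,\qquad z\in Z.
\end{equation}

\begin{Th}\label{Structure}
There is a $\tilde\mu$-summable function $A$ on $Z$, whose values are linear maps from $\R^\ell$ to $\R^{\ell'}$, with the following properties.
\begin{enumerate}[1\textup)]
\item For all $j$ and $n$, the functions $A_{k,j}$ tend to $A|_{V_j}$ in $L_1(Z_n,\tilde\mu)$ as $k\to\infty$.
\item Let $\theta(y,x)=\sum_Q\theta_Q(y)\one_Q(x)$ be a finite sum over cells with bounded Borel $\theta_Q$. Then, for every pattern $F$,
\begin{equation}\label{UpperBound}
\limsup_{k_1\to\infty}\E_s\Big\|\sum_Q\theta_Q\TT[\one_QF_{\kk,s}]\Big\|_{L_1(\mu)}\leq\int_Z|\theta(z)|\,\|A(z)F\|\,d\tilde\mu(z).
\end{equation}
\end{enumerate}
\end{Th}
\begin{proof}
The inner sum in Lemma \ref{Locality} has at most one summand. So that lemma, \eqref{Uniform}, and \eqref{PatternNorm} give
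\begin{equation}\label{RandomTransform}
\limsup_{k_1\to\infty}\int_{Z_n}\big\|[A_{k_p,j_p}(z)]F\big\|\,d\tilde\mu(z)\leq\|\TT\|\,\|F\|+C_F\gamma_n.
\end{equation}
The left hand side increases with $n$, so the last term may be omitted.

Apply \eqref{RandomTransform} to $F=(\prod_{p\leq N}(1+\eps_p)-1)v$, where $v\in V_j$ and all $j_p$ equal $j$. By Lemma \ref{Dirac},
\begin{equation}
\limsup_{k_1\to\infty}\sum_{p<N}\int_{Z_n}|A_{k_p,j}v-A_{k_{p+1},j}v|\,d\tilde\mu\leq6\|\TT\|\,|v|.
\end{equation}
The bound does not depend on $N$. Hence $(A_{k,j})_k$ is a Cauchy sequence in $L_1(Z_n,\tilde\mu)$ for every $n$. Call its limit $A_j$. Passing to the limit in \eqref{RandomTransform}, we get
\begin{equation}
\int_Z\big\|[A_{j_p}(z)]F\big\|\,d\tilde\mu(z)\leq\|\TT\|\,\|F\|
\end{equation}
for all patterns. The case $N=1$ shows that each $A_j$ is summable on $Z$. Now \eqref{OrnsteinUse} with $\delta\to0$ yields
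\begin{equation}
\int_Z\Big|\sum_{j\leq q}A_jv_j\Big|\,d\tilde\mu\leq\|\TT\|\,\Big|\sum_{j\leq q}v_j\Big|,\qquad v_j\in V_j.
\end{equation}
For each $q$, the relations $\sum_{j\leq q}v_j=0$ form a finite dimensional space. Therefore, for almost every $z$, the maps $A_j(z)$ respect all these relations. They are the restrictions of a single linear map $A(z)$ on $\R^\ell$. This proves the first assertion.

To prove the second, write $\theta$ in terms of the cells of a large generation $n$. By Lemma \ref{Locality}, \eqref{Uniform}, and the first assertion, the left hand side of \eqref{UpperBound} is at most $\int_{Z_n}|\theta|\,\|AF\|\,d\tilde\mu+C_F\gamma_n\sup|\theta|$. Let $n\to\infty$.
\end{proof}

\section{Injectivity of the matrix}\label{S5}

From now on, $X$ and $Y$ are as in Theorem \ref{Main}. The symbols $U'$, $D$, $M_\chi$, and $R_\chi$ refer to $Y$. We compose the operators of Proposition \ref{Transference} with the embedding of $X$ into $Y$ and with its left inverse. This gives $T\colon\MM\to Y$ and $S\colon Y\to\Me(G,\R^\ell)$ that satisfy \eqref{LeftInverse} and \eqref{Constraint}.

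The operator $\TT=DT$ has separable range, so it takes values in $L_1(\mu,\R^{\ell'})$ for some finite Borel measure $\mu$ on $U'$. We apply Section \ref{S4} to $\TT$, thinning both $T$ and $S$.

Let $\UU$ be a bounded operator with values in $\Me(G,\R^\ell)$, defined on the span of the elementary functions of all sufficiently large steps. Its \emph{diagonal} consists of the uniformly bounded maps
\begin{equation}
C_{k,j}(\UU)v=\sum_{Q\in\DD_{k-1}}\int_Qr_{k,j}\,d\,\UU[\one_Qr_{k,j}v],\qquad v\in V_j.
\end{equation}
The diagonal of the identity operator consists of identity maps. Let $C_j(\UU)$ be the limit of $C_{k,j}(\UU)$ along a fixed free ultrafilter on $\N$.

\begin{Le}\label{Diagonal}
For every pattern $F$,
\begin{equation}
\big\|[C_{j_p}(\UU)]F\big\|\leq\limsup_{k_1\to\infty}\E_s\|\UU F_{\kk,s}\|.
\end{equation}
\end{Le}
\begin{proof}
Push the charge $\UU F_{\kk,s}$ forward by the map $x\mapsto(\tilde r_p(x))_p$ and average in $s$. We obtain a charge on $\{-1,1\}^N$ of norm at most $\E_s\|\UU F_{\kk,s}\|$. We claim that its density is $[C_{k_p,j_p}(\UU)]F$.

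By linearity, we may assume $F=v\prod_{p\in I}\eps_p$ with $v\in V_{j_{\max I}}$. Write $\tilde r_I=\prod_{p\in I}\tilde r_p$. The Walsh coefficient of our charge at a set $J$ is $\E_s\int\tilde r_J\,d\,\UU[\tilde r_Iv]$. If some $p$ belongs to exactly one of $I$ and $J$, this is zero, as we see by changing all the signs of generation $k_p-1$. If $J=I$ and $p=\max I$, then $\tilde r_I=\sum_Q\pm s_Q\one_Qr_{k_p,j_p}$, where the signs $\pm$ depend on earlier generations only. Averaging over the $s_Q$ gives $C_{k_p,j_p}(\UU)v$. The claim is proved.

It remains to choose large steps $k_1<\ldots<k_N$ for which each $C_{k_p,j_p}(\UU)$ is close to $C_{j_p}(\UU)$.
\end{proof}

\begin{St}\label{Injective}
The map $A(z)$ is injective on a set of positive measure $\tilde\mu$.
\end{St}
\begin{proof}
Consider the operators $f\mapsto M_\chi T[\one_Qf]$, where $Q$ is a cell and either $\chi\in C_0^\infty(U')$ or $\chi\equiv1$; in the latter case $M_\chi$ is the identity. Let $\Lambda$ be a finite linear combination of such operators, and let $\theta$ be the same combination of the functions $\chi(y)\one_Q(x)$.

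The functions $\one_QF_{\kk,s}$ are weakly null by \eqref{PatternNorm}. Thus, by Definition \ref{Modeled}, $\|\Lambda F_{\kk,s}\|_Y$ differs from the norm on the left hand side of \eqref{UpperBound} by $o(1)$, uniformly in $s$. Lemma \ref{Diagonal} and \eqref{UpperBound} now give
\begin{equation}
\big\|[C_{j_p}(S\Lambda)]F\big\|\leq\|S\|\int_Z|\theta|\,\|AF\|\,d\tilde\mu.
\end{equation}
We use \eqref{OrnsteinUse} on both sides and let $\delta\to0$:
\begin{equation}\label{DiagonalBound}
\Big|\sum_{j\leq q}C_j(S\Lambda)v_j\Big|\leq\|S\|\int_Z|\theta|\,\Big|A\sum_{j\leq q}v_j\Big|\,d\tilde\mu,\qquad v_j\in V_j.
\end{equation}
Therefore, the maps $C_j(S\Lambda)$ are the restrictions of a single linear map $C(\theta)$ on $\R^\ell$. By \eqref{DiagonalBound}, this map is determined by $\theta$ and depends on it linearly. By \eqref{Constraint}, it preserves every $V_j$. The same argument applied to $\UU=ST-\mathrm{id}$ shows, by \eqref{LeftInverse}, that $|C(1)a-a|\leq|a|/2$ for all $a\in\R^\ell$. In particular, $\tr C(1)\geq\ell/2$.

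Our functions $\theta$ are dense in $L_1(|A|\,d\tilde\mu)$. So \eqref{DiagonalBound} implies $C(\theta)=\int_Z\theta\,\mathbf{C}\,d\tilde\mu$ with a summable matrix function $\mathbf{C}$. For almost every $z$, the matrix $\mathbf{C}(z)$ preserves every $V_j$, and
\begin{equation}\label{Pointwise}
|\mathbf{C}(z)a|\leq\|S\|\,|A(z)a|,\qquad a\in\R^\ell.
\end{equation}
By continuity, $\mathbf{C}(z)$ preserves all fibers of $\Omega$. The projections associated with the splitting $\R^\ell=\ker\mathbf{C}(z)^\ell\oplus\operatorname{Im}\mathbf{C}(z)^\ell$ are polynomials in $\mathbf{C}(z)$, so they preserve the fibers too. Since $\Omega$ is indecomposable, $\mathbf{C}(z)$ is either nilpotent or invertible. Its trace has positive integral. Hence it is invertible on a set of positive measure, and $A(z)$ is injective there by \eqref{Pointwise}.
\end{proof}

Choose $n$, a cell $Q_0\in\DD_n$, and a Borel subset of $Z_n\cap(U'\times Q_0)$ of positive measure on which $A$ is injective. This subset is the graph of a Borel map $\sigma\colon E\to G$ with $\mu(E)>0$. On the graph, $\tilde\mu$ is the image of $\mu|_E$. We write $A(y)$ for $A(y,\sigma(y))$.

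\begin{St}\label{Membership}
Let $b$ be a bounded Borel function that vanishes outside $E$, and let $v\in V_j$. Then,
\begin{equation}
\lim_{k\to\infty}\dist\big(b\,(r_{k,j}\circ\sigma)\,Av\,\mu,\ \BV^{\Omega'}\big)=0.
\end{equation}
\end{St}
\begin{proof}
Fix $N$ and put $b_Q=b\,\one_{\sigma^{-1}(Q)}$ for $Q\in\DD_N$. Let $y\in E$ and $Q=Q_N(\sigma(y))$. Split $\TT[\one_Qr_{k,j}v](y)$ into the contributions of the cells of generation $k-1$. The cell containing $\sigma(y)$ contributes $r_{k,j}(\sigma(y))A_{k,j}(y,\sigma(y))v$. The other cells are controlled by \eqref{Excess}. By the first assertion of Theorem \ref{Structure},
\begin{multline}
\limsup_{k\to\infty}\Big\|\sum_{Q\in\DD_N}b_Q\TT[\one_Qr_{k,j}v]-b\,(r_{k,j}\circ\sigma)Av\Big\|_{L_1(\mu)}\\
\leq2^j|v|\sup|b|\int_E\omega_y\big(Q_N(\sigma(y))\setminus\{\sigma(y)\}\big)\,d\mu(y).
\end{multline}
The right hand side tends to zero as $N\to\infty$. By \eqref{SupBound}, we may replace each $b_Q$ with a function $\chi_Q\in C_0^\infty(U')$, making an arbitrarily small error that is uniform in $k$. Finally, $T[\one_Qr_{k,j}v]$ is weakly null. So $\chi_Q\TT[\one_Qr_{k,j}v]$ differs by $o(1)$ from $R_{\chi_Q}T[\one_Qr_{k,j}v]\in\BV^{\Omega'}$.
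\end{proof}

\section{Blow-up and the linear change of variables}\label{S6}

Let $\mathrm{p}(\xi)$ be the orthogonal projection onto $\Omega'(\xi)^\perp$. We will use the classical fact that a smooth homogeneous multiplier of order zero is of weak type $(1,1)$ and is bounded on $L_4$, both on $\R^{d'}$ and on $\Tor^{d'}$; see \cite{Stein1970} and \cite{CZ1954}.

The first lemma handles singular measures. It is a variant of the theorem of De Philippis and Rindler \cite{DPR2016}. Since our constraints need not be differential, we give a proof.

\begin{Le}\label{Singular}
Assume the vectors $u_1,\ldots,u_q$ do not lie in a common fiber of $\Omega'$. Let $\nu$ be a finite singular measure on $\R^{d'}$, and let $\nu_i$ be scalar charges with $|\nu_i|=\nu$. Then,
\begin{equation}
\|\nu\|\leq C\sum_i\dist(u_i\nu_i,\BV^{\Omega'}),
\end{equation}
where $C$ depends only on $\Omega'$ and the vectors $u_i$.
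\end{Le}
\begin{proof}
Take $\chi_i\in C_0^\infty(\R^{d'})$ such that $|\chi_i|\leq1$ and $\chi_i\nu_i$ is close to $\nu$ in norm. By \eqref{Commutator}, multiplication by $\chi_i$ maps $\BV^{\Omega'}$ into $\BV^{\Omega'}+L_1$. Thus, $u_i\nu=g_i+f_i+e_i$, where $g_i\in\BV^{\Omega'}$, $f_i\in L_1$, and $\|e_i\|$ exceeds $\dist(u_i\nu_i,\BV^{\Omega'})$ by as little as we wish. Consequently,
\begin{equation}\label{Elliptic}
\hat\nu(\xi)=\sum_i\mathrm{m}_i(\xi)\cdot\big(\hat e_i(\xi)+\hat f_i(\xi)\big),\qquad\mathrm{m}_i(\xi)=\frac{\mathrm{p}(\xi)u_i}{\sum_j|\mathrm{p}(\xi)u_j|^2},\qquad\xi\ne0.
\end{equation}
The denominator does not vanish, so the $\mathrm{m}_i$ are smooth and homogeneous of order zero.

Mark the push-forward under the map $y\mapsto Ny\in\Tor^{d'}$ by the superscript $N$. Restricting \eqref{Elliptic} to $N\Z^{d'}$, we see that $\nu^N-\|\nu\|$ is the sum of the periodic multipliers $\mathrm{m}_i$ applied to $e_i^N+f_i^N-\int f_i$. The measure $\nu^N$ is singular. So the Poisson integrals of $\nu^N-\|\nu\|$ tend to $-\|\nu\|$ almost everywhere. The weak type inequality yields
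\begin{equation}
\|\nu\|\leq C\sum_i\Big(\|e_i\|+\Big\|f_i^N-\int f_i\Big\|_{L_1(\Tor^{d'})}\Big).
\end{equation}
The last norms tend to zero as $N\to\infty$: this is convergence of Riemann sums for continuous compactly supported $f_i$, and the general case follows by density.
\end{proof}

The second lemma produces the map $L$. Let $B$ be the unit ball of $\R^{d'}$.

\begin{Le}\label{Characters}
Let $d\geq2$. Suppose that a unit vector $\eta_\lambda\in\R^{d'}$ is given for each $\lambda\in\Z^d\setminus\{0\}$, and that $\eta_\lambda$ and $\eta_{\lambda'}$ are not parallel whenever $\lambda$ and $\lambda'$ are not. Let $\tau_n\colon B\to\Tor^d$ be measurable maps. Assume that the functions $u_{n,\lambda}=\one_Be^{2\pi i\scalprod{\lambda}{\tau_n}}$ satisfy
\begin{equation}\label{Directional}
\lim_{n\to\infty}\int\frac{\scalprod{w}{\xi}^2}{|\xi|^2}\,|\hat u_{n,\lambda}(\xi)|^2\,d\xi=0\qquad\text{for all }w\perp\eta_\lambda.
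\end{equation}
Then there is a linear map $L\colon\R^d\to\R^{d'}$ such that $L\lambda$ is a non-zero multiple of $\eta_\lambda$ for every $\lambda\in\Z^d\setminus\{0\}$.
\end{Le}
\begin{proof}
Condition \eqref{Directional} says that
\begin{equation}\label{Divergence}
\partial_wu_{n,\lambda}=\operatorname{div}\Xi_{n,\lambda,w},\qquad\|\Xi_{n,\lambda,w}\|_{L_2}\to0,\qquad w\perp\eta_\lambda.
\end{equation}
The assumptions imply $d'\geq2$. A weak limit of $u_{n,\lambda}$ is compactly supported and constant in a direction $w\ne0$. Hence $u_{n,\lambda}\to0$ weakly.

\emph{Choice of the scale.} Fix $\lambda_0\ne0$. By weak convergence, there are $\delta_n\to0$ such that the averages of $u_{n,\lambda_0}$ over all balls of radius $\delta_n$ tend to zero uniformly. We use the Hardy--Littlewood maximal inequality and a diagonal procedure to choose Lebesgue points $y_n\in\frac12B$ of $u_{n,\lambda_0}$ with the following property. For each $\lambda$ and each $w$ from a basis of $\eta_\lambda^\perp$, the maximal function of $|\Xi_{n,\lambda,w}|^2$ at $y_n$ tends to zero.

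The average of $u_{n,\lambda_0}$ over the ball $y_n+\varrho B$ is continuous in $\varrho$, and its modulus tends to one as $\varrho\to0$. So, for large $n$, its modulus equals $\frac12$ at some $\varrho_n<\delta_n$. Put $U_{n,\lambda}(y)=u_{n,\lambda}(y_n+\varrho_ny)$. After passing to a subsequence, $U_{n,\lambda}\to H_\lambda$ weakly* in $L_\infty(\R^{d'})$ for every $\lambda$. The average of $H_{\lambda_0}$ over $B$ has modulus $\frac12$.

By the choice of $y_n$, the rescaled fields $\Xi_{n,\lambda,w}(y_n+\varrho_n\,\cdot)$ tend to zero in $L_2$ locally. Thus, by \eqref{Divergence}, $\partial_wU_{n,\lambda}\to0$ in $W_2^{-1}$ locally whenever $w\perp\eta_\lambda$. In particular, $H_\lambda$ depends on $\scalprod{\eta_\lambda}{y}$ only.

\emph{Multiplicativity.} Let $\lambda$ and $\lambda'$ be non-parallel. Take $w\perp\eta_{\lambda'}$ with $\scalprod{w}{\eta_\lambda}=1$. The curl of $U_{n,\lambda}\eta_\lambda$ and the divergence of $U_{n,\lambda'}w$ tend to zero in $W_2^{-1}$ locally. By the div-curl lemma of Murat and Tartar \cite{Murat1978}, the scalar product of these two bounded fields converges weakly to the scalar product of their limits. On every fixed ball, $U_{n,\lambda}U_{n,\lambda'}=U_{n,\lambda+\lambda'}$ for large $n$. Therefore,
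\begin{equation}\label{Multiplicative}
H_{\lambda+\lambda'}=H_\lambda H_{\lambda'}\quad\text{for non-parallel }\lambda,\lambda';\qquad H_{-\lambda}=\overline{H_\lambda}.
\end{equation}
If $\lambda$ is not parallel to $\lambda_0$, then $H_{\lambda_0}=H_{\lambda_0+\lambda}H_{-\lambda}=H_{\lambda_0}|H_\lambda|^2$. The functions $H_{\lambda_0}$ and $H_\lambda$ depend on independent coordinates, and $H_{\lambda_0}\ne0$. So $|H_\lambda|=1$ almost everywhere. Repeating the argument with such a $\lambda$ in place of $\lambda_0$, we get $|H_\lambda|=1$ for all $\lambda$.

\emph{Conclusion.} Given $\lambda$, take $\lambda'$ not parallel to it, and take $w\perp\eta_{\lambda+\lambda'}$ with $\scalprod{w}{\eta_\lambda}=1$. By \eqref{Multiplicative}, for every $t\in\R$,
\begin{equation}
H_\lambda(y+tw)\overline{H_\lambda(y)}=H_{\lambda'}(y)\overline{H_{\lambda'}(y+tw)}\qquad\text{for almost every }y.
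\end{equation}
The two sides depend on independent coordinates, so they are constant in $y$. Thus, $H_\lambda$ is a function of one variable that is an eigenfunction of all translations. This means $H_\lambda(y)=c_\lambda e^{2\pi i\scalprod{L(\lambda)}{y}}$ with $L(\lambda)\in\R\eta_\lambda$. Put $L(0)=0$.

By \eqref{Multiplicative}, $L$ is odd and additive on non-parallel pairs. Adding an auxiliary non-parallel vector, we see it is additive on all pairs. So it extends to a linear map. We have $L\lambda_0\ne0$, because $H_{\lambda_0}$ is unimodular and its average over $B$ has modulus $\frac12$. If $L\lambda=0$ for some $\lambda\ne0$, then $\lambda$ is not parallel to $\lambda_0$. In that case the non-zero vector $L\lambda_0=L(\lambda_0+\lambda)$ is parallel to both $\eta_{\lambda_0}$ and $\eta_{\lambda_0+\lambda}$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
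Let $E$, $\sigma$, and $A$ be as in Proposition \ref{Membership}. Decreasing $E$, we may assume that $\mu|_E$ is either singular, or absolutely continuous with density bounded away from zero on $E$.

\emph{The singular case.} Let $A_0$ be an injective matrix in the essential range of $A$ on $E$. Choose a basis $v_i\in V_{j_i}$ of $\R^\ell$. Suppose the vectors $A_0v_i$ do not lie in a common fiber of $\Omega'$. Let $\nu\ne0$ be the restriction of $\mu$ to the set $\{y\in E\mid|A(y)-A_0|<\delta\}$. Apply Lemma \ref{Singular} with $u_i=A_0v_i$ and $\nu_i=(r_{k,j_i}\circ\sigma)\nu$, and let $k\to\infty$. By Proposition \ref{Membership}, we get $\|\nu\|\leq C\delta\|\nu\|\sum_i|v_i|$ with $C$ independent of $\delta$. This is false for small $\delta$.

So $A_0$ maps the whole space $\R^\ell$ into one fiber of $\Omega'$, and the first assertion holds. Under the assumptions of the second assertion this case does not occur, because then $\dim\Omega'=\dim\Omega<\ell$.

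\emph{The absolutely continuous case.} Pick a point in each element of $G_k$, and let $\tau_k(y)\in\Tor^d$ be the point picked in the $k$-th coordinate of $\sigma(y)$. Then $r_{k,j}\circ\sigma=h_j\circ\tau_k$ on $E$. Extend $\tau_k$ by zero outside $E$.

Let $y_0\in E$ be a Lebesgue point of $\one_EA$, and put $A_0=A(y_0)$. We apply Proposition \ref{Membership} with $b\mu$ equal to the Lebesgue measure on $E\cap(y_0+\varrho B)$. The space $\BV^{\Omega'}$ is invariant under translations and dilations, so we may rescale this ball to $B$. Let $\varrho\to0$ and choose $k$ large depending on $\varrho$. This produces measurable maps $B\to\Tor^d$, which we again call $\tau_n$, such that
\begin{equation}\label{BlownUp}
\dist\big(\one_B\,(h_j\circ\tau_n)\,A_0v,\ \BV^{\Omega'}\big)\to0,\qquad j\in\N,\quad v\in V_j.
\end{equation}

The function $e^{2\pi it}$ is a constant multiple of $\int_0^1h(t+c)e^{-2\pi ic}\,dc$. Since $h$ has bounded variation, the Riemann sums of this integral converge uniformly in $t$. Therefore, \eqref{BlownUp} holds for all $v\in\Omega(\lambda)$ with the real or imaginary part of $u_{n,\lambda}=\one_Be^{2\pi i\scalprod{\lambda}{\tau_n}}$ in place of $\one_B(h_j\circ\tau_n)$.

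The multiplier $\mathrm{p}$ annihilates $\BV^{\Omega'}$. By mollification and the weak type inequality, the images of $u_{n,\lambda}A_0v$ under this multiplier tend to zero in $L_{1,\infty}$. They are bounded in $L_4$, so they tend to zero in $L_2$. If $(v_i)$ is a basis of $\Omega(\lambda)$, we obtain
\begin{equation}\label{Concentration}
\int\sum_i|\mathrm{p}(\xi)A_0v_i|^2\,|\hat u_{n,\lambda}(\xi)|^2\,d\xi\to0,\qquad\text{while}\quad\int|\hat u_{n,\lambda}|^2=|B|.
\end{equation}
Hence $\sum_i|\mathrm{p}(\xi)A_0v_i|^2$ vanishes at some unit vector $\xi=\eta_\lambda$. In other words, $A_0\Omega(\lambda)\subset\Omega'(\eta_\lambda)$. Rational directions are dense and the sphere is compact, so $A_0$ maps every fiber of $\Omega$ into a fiber of $\Omega'$. The first assertion is proved.

Under the assumptions of the second assertion, $A_0\Omega(\lambda)=\Omega'(\eta_\lambda)$. Since $\Omega'$ is separating, $\pm\eta_\lambda$ are the only zeros of the weight in \eqref{Concentration} on the unit sphere. So \eqref{Concentration} implies \eqref{Directional}. Since $\Omega$ is separating, non-parallel $\lambda$ and $\lambda'$ give non-parallel $\eta_\lambda$ and $\eta_{\lambda'}$. Lemma \ref{Characters} provides a linear map $L$ with $A_0\Omega(\lambda)=\Omega'(L\lambda)$ for all $\lambda\in\Z^d\setminus\{0\}$. By homogeneity and continuity,
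\begin{equation}
A_0\Omega(\xi)=\Omega'(L\xi),\qquad\xi\notin\ker L.
\end{equation}
If $\ker L$ contained a vector $\xi_0\ne0$, we would have $\Omega(\xi+\xi_0)=\Omega(\xi)$ for $\xi\notin\ker L$. The vectors $\xi+\xi_0$ and $\xi$ are not parallel, so this contradicts the separation property. Thus, $L$ is injective.
\end{proof}

\end{document}
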